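\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{A Stretched Exponential Scaling Law for the Microscopic, Two-Dimensional Two-Well Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much energy a square-to-rectangular shape-memory material needs in order to form a microstructure that is not a simple laminate. For frame indifferent lattice Hamiltonians with lattice constant $\eps$, and for their diffuse and sharp interface counterparts, the minimal energy under any affine boundary condition from the interior of the quasiconvex hull lies between $\eps\exp(c\sqrt{|\log\eps|})$ and $\eps\exp(C\sqrt{|\log\eps|\log|\log\eps|})$. The lower bound comes from a quantitative form of the Dolzmann--M\"uller rigidity theorem, which remains valid beyond finite perimeter. The upper bound comes from exactly stress-free deformations with a very small singular set. Together they place the threshold between rigidity and flexibility at the modulus of continuity $r\exp(|\log r|^{1/2+o(1)})$.
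\end{abstract}

\tableofcontents

\section{Introduction}

Kitavtsev, Luckhaus and R\"uland \cite{KLR} studied an atomistic model of the square-to-rectangular transformation on a lattice of spacing $1/n$. They showed that deformations of energy $O(1/n)$ converge to laminates, and they identified the surface energy of the limit. This article is about where that regime ends. We ask how much energy is needed to form any other microstructure, and whether the lattice model and the continuum models give the same answer.

\subsection{Continuum models: rigidity, flexibility and scaling}

Let $0<b<a$ with $ab=1$. In the theory of Ball and James \cite{BJ92}, the stress-free deformations of the martensitic phase solve
\begin{equation}\label{eq:incl}
\nabla u\in K:=SO(2)U_0\cup SO(2)U_1,\qquad U_0=\begin{pmatrix}a&0\\0&b\end{pmatrix},\quad U_1=\begin{pmatrix}b&0\\0&a\end{pmatrix}.
\end{equation}
A solution whose gradient depends only on $x_1+x_2$, or only on $x_1-x_2$, is a \emph{simple laminate}. The quasiconvex hull $K^{qc}$ is the closure of
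\[
\cU:=\{F\in\R^{2\times2}:\ \det F=1,\ |F(e_1\pm e_2)|^2<a^2+b^2\}.
\]
Two classical theorems describe the extremes. Dolzmann and M\"uller \cite{DM95} proved that a solution whose phases have finite perimeter is locally a simple laminate. M\"uller and \v Sver\'ak \cite{MS99} constructed, for every $F\in\cU$, Lipschitz solutions with boundary values $Fx$, and these cannot be laminates. Della Porta and R\"uland \cite{DR20} showed that such solutions can have gradients in $W^{s,p}$ for small $sp>0$.

The quantitative form of this dichotomy is a scaling law, see \cite{RTZ19}. For $u\in H^2(\Omega,\R^2)$, respectively for $u\in H^1(\Omega,\R^2)$ and $\chi\in BV(\Omega,\{0,1\})$, consider
\begin{align*}
E_\eps(u)&:=\int_\Omega \dist^2(\nabla u,K)+\eps^2|\nabla^2u|^2\,dx,\\
E^{sh}_\eps(u,\chi)&:=\int_\Omega\dist^2(\nabla u,SO(2)U_\chi)\,dx+\eps|D\chi|(\Omega).
\end{align*}
Energies of order $\eps$ lead to sharp interface limits \cite{CS06}. For boundary data given by the average of a simple laminate, which lie on the boundary of $\cU$, Chan and Conti \cite{CC15} obtained the law $\eps^{2/3}$ on rectangles. For $F\in\cU$, Lorent \cite{Lo06,Lo09} compared singular perturbations with finite element discretizations, but the order of either was left open. Compactness shows that the minimal energy divided by $\eps$ diverges, and gives no rate. The problem is raised in \cite[Section 1.2]{DR20}, where it is suggested that interior data should not be cheaper than data on the boundary of $\cU$. Lower bounds for laminates of second order are known for wells without rotational invariance; see \cite{HMR26}, where the frame indifferent case is named as a goal.

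\subsection{The microscopic two-well problem}

\subsubsection{Setting}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. For $u:n^{-1}\Z^2\to\R^2$ let $\nabla_n^\pm u(x)$ be the matrix with columns $\pm n(u(x\pm e_j/n)-u(x))$, $j=1,2$. We identify $u$ with its interpolation which is affine on the triangles $\Delta^\pm_x:=\conv\{x,x\pm e_1/n,x\pm e_2/n\}$. The Hamiltonian is
\[
H_n(u):=\sum_{x\in\Omega\cap n^{-1}\Z^2}n^{-2}\,h\big(\nabla_n^+u(x),\nabla_n^-u(x)\big).
\]
We make two assumptions on the density $h$.
\begin{itemize}
\item[(H1)] For some $c_0>0$,
\[
h(G^+,G^-)\ge c_0\min_{k\in\{0,1\}}\big[\dist^2(G^+,SO(2)U_k)+\dist^2(G^-,SO(2)U_k)\big].
\]
\item[(H2)] $h(G,G)=0$ for $G\in K$, and $h$ is bounded on bounded sets.
\end{itemize}
These are modeled on the class of Hamiltonians in \cite{KLR}. By (H1), the four bonds of a low energy atom belong to the same variant, and this is the only source of surface energy. As in \cite{KLR}, one may also impose the \emph{non-interpenetration condition} $\det\nabla_n^\pm u>0$. In that case (H1) is needed only for matrices of positive determinant.

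\subsubsection{Main results}

\begin{theorem}[Scaling law]\label{thm:scaling}
Let $F\in\cU$. Let $m_\eps$ denote the infimum of $E_\eps$ or of $E_\eps^{sh}$ subject to $u=Fx$ on $\p\Omega$, or, for $\eps=1/n$, the infimum of $H_n$ subject to $u=Fx$ at the lattice points outside $\Omega$. There are $c,C>0$, depending only on $a$, such that for all sufficiently small $\eps$
\[
\eps\exp\Big(c\sqrt{|\log\eps|}\Big)\le m_\eps\le\eps\exp\Big(C\sqrt{|\log\eps|\,\log|\log\eps|}\Big).
\]
Under the non-interpenetration condition the lower bound always holds, and the upper bound holds if $a/b<\sqrt2$.
\end{theorem}

Thus $m_\eps=\eps\exp(|\log\eps|^{1/2+o(1)})$ in all three models. The minimal energy exceeds $\eps|\log\eps|^N$ for every $N$, yet it is far below $\eps^{2/3}$. We do not know whether the factor $\log|\log\eps|$ can be removed.

The lower bound rests on a quantitative rigidity theorem. For $\chi:V\to\{0,1\}$ define the \emph{perimeter at resolution $\eps$} by
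\[
P_\eps(\chi,V):=\sup_{z\in\R^2}\frac1{|z|+\eps}\int_{V\cap(V-z)}|\chi(x+z)-\chi(x)|\,dx .
\]
It is always finite for bounded $V$, and it is at most $|D\chi|(V)$ for convex $V$.

\begin{theorem}[Rigidity]\label{thm:rigid}
There is $c_*=c_*(a)>0$ with the following property. Let $Q$ be a square with sides parallel to $e_1\pm e_2$, and let $Q^*$ be the concentric square of four times the size. Let $\eps\in(0,1)$, and suppose that $u\in H^1(Q^*,\R^2)$ and $\chi:Q^*\to\{0,1\}$ satisfy $\int_{Q^*}\dist^2(\nabla u,SO(2)U_\chi)\le\eps$. Then there is a simple laminate $v$ with
\[
\int_Q|\nabla u-\nabla v|^2dx\le C(a,Q)\big(1+P_\eps(\chi,Q^*)\big)\exp\Big(-c_*\sqrt{|\log\eps|}\Big).
\]
\end{theorem}

Combined with Lemma \ref{lem:spin}, this shows that lattice deformations are locally close to simple laminates at all energies up to $n^{-1}\exp(c\sqrt{\log n})$, and not only at the order $n^{-1}$ considered in \cite{KLR}. The next theorem shows that the power $1/2$ of the logarithm cannot be improved.

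\begin{theorem}[Flexibility]\label{thm:flex}
Let $F\in\cU$. There are a map $u:\R^2\to\R^2$ and a closed set $\Sigma$ with $\p\Omega\subset\Sigma\subset\overline\Omega$ such that
\begin{itemize}
\item[(a)] $u=Fx$ outside $\Omega$, and $b|x-x'|\le|u(x)-u(x')|\le a|x-x'|$ for all $x,x'$;
\item[(b)] in $\Omega\setminus\Sigma$ the gradient of $u$ is locally constant and lies in $K$;
\item[(c)] with $C=C(a)$, for all sufficiently small $\eps$,
\[
|\{\dist(\cdot,\Sigma)\le\eps\}|\le\eps\exp\Big(C\sqrt{|\log\eps|\,\log|\log\eps|}\Big).
\]
\end{itemize}
\end{theorem}

\begin{cor}[The threshold]\label{cor:threshold}
Let $u$ solve \eqref{eq:incl} in $\Omega$, let $\chi$ be its phase indicator, and put
\[
\omega(r):=\sup_{|z|\le r}\int_{\Omega\cap(\Omega-z)}|\chi(x+z)-\chi(x)|\,dx.
\]
If $\omega(r)\le r\exp(c\sqrt{|\log r|})$ for some $c<c_*$ and all small $r$, then $u$ is locally a simple laminate. This is false under the assumption $\omega(r)\le r\exp(C\sqrt{|\log r|\log|\log r|})$, if $C$ is large.
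\end{cor}

The theorem of Dolzmann and M\"uller is the case $\omega(r)=O(r)$.

We explain where the square root comes from. Both variants stretch the two diagonal directions by the same amount. In coordinates along the diagonals, the defect that separates a deformation from a laminate is therefore the mixed derivative $\p_1\p_2u$. If the perimeter is $M$, the mass of this defect is at most $CM$ at every resolution. Our main observation (Lemma \ref{lem:cancel}) is that the defect cannot keep a fixed direction. Because of the resulting cancellation, its mass grows by a fixed factor whenever the resolution is refined by a power of $M$. Only $O(\log M)$ such refinements are possible, and so $|\log\eps|\lesssim(\log M)^2$. The construction mirrors this count. Each generation replaces a region by parallel twins of spacing $\rho$. What remains has size $\rho$ and a total length which grows only by a logarithmic factor.

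Several tools have a history. The commutator estimates are in the spirit of \cite{CET94}, and $\p_1\p_2u$ appears as a defect measure, for a different energy, in the work of Goldman and Merlet \cite{GM}. The pyramids in Lemma \ref{lem:taut} adapt a scalar construction, see \cite{Ce93}. The rhombus in Lemma \ref{lem:dilute} is a version of Conti's volume preserving construction \cite{Co08}. Measuring convex integration solutions by counting the sets in their coverings goes back to R\"uland, Zillinger and Zwicknagl \cite{RZZ18}. Stretched exponentials also occur for the Tartar square \cite{RT22,Ma26}. There they describe the entire energy and reflect the absence of rank-one connections. Here they are a correction to the surface energy.

\subsection{Organization of the article}

Section \ref{sec:rigid} proves Theorem \ref{thm:rigid} and Section \ref{sec:flex} proves Theorem \ref{thm:flex}. They are independent of each other. In Section \ref{sec:scaling} we deduce Theorem \ref{thm:scaling} and Corollary \ref{cor:threshold}. Appendix \ref{app:spin} compares the three energies.

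\section{Rigidity}\label{sec:rigid}

We compose all deformations with the similarity that has the columns $(e_1\mp e_2)/\sqrt{a^2+b^2}$, and keep the names of the wells. With $d:=2/(a^2+b^2)\in(0,1)$ we then have
\begin{equation}\label{eq:normal}
\begin{split}
K&=\{F:\ |Fe_1|=|Fe_2|=1,\ \det F=d\},\\
\cU&=\{F:\ |Fe_1|<1,\ |Fe_2|<1,\ \det F=d\}.
\end{split}
\end{equation}
For a simple laminate $v$, one of $\p_1v,\p_2v$ is a constant unit vector. These coordinates are used from now on, except where the lattice appears. We write $Q_r(x):=x+(-r,r)^2$, $Q_r:=Q_r(0)$ and $\p_{12}:=\p_1\p_2$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Commutator estimates}

In this subsection and the next, $u:Q_4\to\R^2$ satisfies $|\nabla u|\le L$, and constants depend only on $d$ and $L$. The error at scale $\rho$ is measured by
\[
e_\rho(x):=\fint_{B_\rho}|\nabla u(x+z)-\nabla u(x)|^2+\dist(\nabla u(x+z),K)\,dz.
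\]
Fix an even probability density $\phi\in C_c^\infty(B_{1/2})$ which is positive on $\overline{Q_{1/4}}$, and put $\phi_\rho:=\rho^{-2}\phi(\cdot/\rho)$. A \emph{regularization at scale $\rho$} is a function $u*\phi_\rho*\pi$, where $\pi$ is a probability measure supported in $\overline{B_{\rho/2}}$.

\begin{lem}\label{lem:comm}
Let $v$ be a regularization at scale $\rho$. Then almost everywhere
\begin{gather}
|\nabla v-\nabla u|^2+\big||\p_1v|^2-1\big|+\big||\p_2v|^2-1\big|+|\det\nabla v-d|\le Ce_\rho,\label{eq:comm1}\\
|\p_{12}v|\le C\rho^{-1}\min\{e_\rho,1\}.\label{eq:comm2}
\end{gather}
\end{lem}

\begin{proof}
The kernel $k=\phi_\rho*\pi$ is supported in $B_\rho$ and satisfies $|k|+\rho|\nabla k|\le C\rho^{-2}$. Fix $x$ and let $G:=\nabla v(x)$. By Jensen's inequality $|G-\nabla u(x)|^2\le Ce_\rho(x)$, and hence $\fint_{B_\rho(x)}|\nabla u-G|^2\le Ce_\rho(x)$.

Let $P(F)$ be one of $|Fe_1|^2-1$, $|Fe_2|^2-1$ and $\det F-d$. Then $|P(\nabla u)|\le C\dist(\nabla u,K)$, and
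\[
P(\nabla u)=P(G)+DP(G)(\nabla u-G)+O(|\nabla u-G|^2).
\]
Integration against $k(x-\cdot)$ gives \eqref{eq:comm1}. Integration against $\p_jk(x-\cdot)$ gives $|DP(G)\p_j\nabla v(x)|\le C\rho^{-1}e_\rho(x)$. For the first two choices of $P$, with $j=2$ and $j=1$, this says that $|G^T\p_{12}v(x)|\le C\rho^{-1}e_\rho(x)$. If $e_\rho(x)$ is small, then $\det G\ge d/2$ and \eqref{eq:comm2} follows. Otherwise it follows from $|\nabla^2v|\le C/\rho$.
\end{proof}

\subsection{Cancellation in the mixed derivative}

The next lemma says that the mixed derivative is small wherever it points essentially in one direction.

\begin{lem}\label{lem:cancel}
There are $\lambda_0,C>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $Q_R(x_0)\subset Q_4$. Let $U$ be a regularization at scale $\lambda^3R$, let $\mu:=\p_{12}U$, and let $\xi$ be a unit vector. Put
\[
m:=\int_{Q_{R/4}(x_0)}|\mu|,\qquad D:=\int_{Q_{R/4}(x_0)}(|\mu|-\xi\cdot\mu).
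\]
Then
\begin{equation}\label{eq:cancel}
\int_{Q_{R/16}(x_0)}|\mu|\le C\sqrt{mD}+\frac CR\int_{Q_{R/4}(x_0)}\big(e_{\lambda R}+\lambda^{-1}e_{\lambda^2R}+\lambda^{-2}e_{\lambda^3R}\big).
\end{equation}
\end{lem}

\begin{proof}
By scaling and by a rotation of the target we may take $x_0=0$, $R=1$ and $\xi=e_2$. Write $U=(w,\zeta)$, denote derivatives of $w$ and $\zeta$ by subscripts, and let $I:=(-\frac14,\frac14)$ and $Q:=I^2$. Since $w_{12}^2\le2|\mu|(|\mu|-\zeta_{12})$ and $D\le2m$, the number $B:=\sqrt{2mD}$ satisfies
\begin{equation}\label{eq:B}
\int_Q|w_{12}|\le B,\qquad\int_Q(\zeta_{12})_-\le D\le B.
\end{equation}

\emph{Step 1: Freezing the gradient of $w$.} Let $\hat w$ be the first component of $u*\phi_\lambda$, and put
\[
f(x_1):=\fint_I\hat w_1\,dx_2,\qquad g(x_2):=\fint_I\hat w_2\,dx_1 .
\]
Then $|f|+|g|+\lambda|f'|+\lambda|g'|\le C$. For $x\in Q$ and any $\theta>0$,
\[
|w_1(x)-f(x_1)|\le\int_I|w_{12}|\,dx_2+\theta+\frac1\theta\fint_I|w_1-\hat w_1|^2dx_2,
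\]
and the left side is also bounded by $C$. The same holds for $w_2-g$ with the variables exchanged. By \eqref{eq:B} and \eqref{eq:comm1} there are thus functions $0\le\alpha,\beta\le C$ on $I$ such that
\[
|w_1-f|\le\theta+\alpha(x_1),\qquad|w_2-g|\le\theta+\beta(x_2)\qquad\text{in }Q,
\]
\begin{equation}\label{eq:alpha}
\int_I(\alpha+\beta)\le2B+\frac C\theta\int_Q(e_\lambda+e_{\lambda^3}).
\end{equation}

\emph{Step 2: The determinant constraint becomes linear.} Since $\det\nabla U=w_1\zeta_2-w_2\zeta_1$, Step 1 and \eqref{eq:comm1} give
\[
f\zeta_2-g\zeta_1\ge d-C(\theta+\alpha+\beta+e_{\lambda^3})\quad\text{in }Q.
\]
Let a bar denote convolution with $\phi_{\lambda^2}$. Then $\bar U$ is a regularization at scale $\lambda^2$. The functions $f,g$ vary by at most $C\lambda$ over the distance $\lambda^2$. We fix $\theta$ and $\lambda_0$ so small that in $Q_{1/5}$
\[
f\bar\zeta_2-g\bar\zeta_1\ge\tfrac d2-C\big(\bar\alpha+\bar\beta+\overline{e_{\lambda^3}}\big).
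\]
We multiply by $(\bar\zeta_{12})_+=\bar\zeta_{12}+(\bar\zeta_{12})_-$, which is at most $C\lambda^{-2}$, and obtain
\begin{equation}\label{eq:point}
\tfrac d2\,\bar\zeta_{12}\le\big(f\bar\zeta_2-g\bar\zeta_1+C\bar\alpha+C\bar\beta\big)\bar\zeta_{12}+C\lambda^{-2}\,\overline{e_{\lambda^3}}+C(\bar\zeta_{12})_-.
\end{equation}

\emph{Step 3: Integration by parts.} We integrate \eqref{eq:point} against a fixed $\omega\in C_c^\infty(Q_{1/5},[0,1])$ with $\omega=1$ on $Q_{1/8}$. On the left,
\[
\int\omega\bar\zeta_{12}=\int\bar\omega\zeta_{12}\ge\int_{Q_{1/16}}|\mu|-D.
\]
On the right we use $\bar\zeta_2\bar\zeta_{12}=\frac12\p_1(|\p_2\bar U|^2-1)-\bar w_2\bar w_{12}$. By \eqref{eq:comm1} and \eqref{eq:B},
\[
\Big|\int\omega f\bar\zeta_2\bar\zeta_{12}\Big|\le\frac12\int|\p_1(\omega f)|\,\big||\p_2\bar U|^2-1\big|+C\int_Q|w_{12}|\le\frac C\lambda\int_Qe_{\lambda^2}+CB.
\]
The term with $g$ is treated in the same way. Since $\bar\alpha$ does not depend on $x_2$,
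\[
\int\omega\bar\alpha\,\bar\zeta_{12}=-\int\p_2\omega\,\bar\alpha\,\bar\zeta_1\le C\int_I\alpha,
\]
and likewise for $\bar\beta$. The last two terms in \eqref{eq:point} contribute at most $C\lambda^{-2}\int_Qe_{\lambda^3}+CD$. Together with \eqref{eq:alpha} this proves \eqref{eq:cancel}.
\end{proof}

We now iterate the lemma over many scales.

\begin{prop}\label{prop:iter}
Let $M\ge1$, $\eps\in(0,1)$, and suppose that $\int_{Q_3}e_\rho\le M\rho$ for all $\rho\in[\eps,\frac14]$. Then there is a smooth map $v$ with $|\nabla v|\le L$ and
\[
\int_{Q_1}|\nabla u-\nabla v|^2+|\p_{12}v|\,dx\le CM\exp\big(-c\sqrt{|\log\eps|}\big).
\]
\end{prop}

\begin{proof}
Let $\Lambda:=|\log\eps|$. We may assume that $\Lambda$ is large, since otherwise $v=0$ works. Put
\[
\lambda:=e^{-\sqrt\Lambda},\qquad R_k:=\lambda^{3k+1},\qquad N:=\lfloor(\sqrt\Lambda-1)/3\rfloor,
\]
so that $R_N\ge\eps$. Define $v_N:=u*\phi_{R_N}$, and $v_k:=v_{k+1}*\phi_{R_k}$ for $k<N$. Each $v_k$ is a regularization at scale $R_k$. Let $l_0:=1$, $l_{k+1}:=l_k+2R_k\le2$, and
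\[
J_k:=\int_{Q_{l_k}}|\p_{12}v_k| .
\]
By \eqref{eq:comm2} we have $J_N\le CM$.

Fix $k<N$ and write $R=R_k$ and $\mu=\p_{12}v_{k+1}$. Define $m:=|\mu|*\phi_R$ and $D:=m-|\p_{12}v_k|$. Given $x$, choose a unit vector $\xi$ with $\xi\cdot\p_{12}v_k(x)=|\p_{12}v_k(x)|$. Then $D(x)=((|\mu|-\xi\cdot\mu)*\phi_R)(x)$. Since $\phi_R\ge cR^{-2}$ on $Q_{R/4}$, Lemma \ref{lem:cancel} yields
\[
\fint_{Q_{R/16}(x)}|\mu|\le C\sqrt{m(x)D(x)}+\frac CR\fint_{Q_{R/4}(x)}\big(e_{\lambda R}+\lambda^{-1}e_{\lambda^2R}+\lambda^{-2}e_{\lambda^3R}\big).
\]
We integrate over $x\in Q_{l_k+R}$. The integral of the left side is at least $\int_{Q_{l_k+R/2}}|\mu|\ge J_k$. The integrals of $m$ and $D$ are at most $J_{k+1}$ and $J_{k+1}-J_k$. Therefore
\[
J_k\le C_1\sqrt{J_{k+1}(J_{k+1}-J_k)}+CM\lambda.
\]
Choose $\eta\in(0,1)$ with $C_1\sqrt\eta\le1-\eta$. If $J_k>(1-\eta)J_{k+1}$, then the square root is at most $\sqrt\eta J_{k+1}$. In either case
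\[
J_k\le(1-\eta)J_{k+1}+CM\lambda .
\]
Hence $J_0\le CM((1-\eta)^N+\lambda)$. Moreover, $\int_{Q_1}|\nabla u-\nabla v_0|^2\le CM\lambda$ by \eqref{eq:comm1}. We take $v=v_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}

A translation and a dilation change $\eps$ and $P_\eps$ only by bounded factors, so we may assume $Q=Q_1$ and $Q^*=Q_4$. Let $M:=1+P_\eps(\chi,Q_4)$.

\emph{Step 1: The hypothesis of Proposition \ref{prop:iter}.} By the truncation result \cite[Proposition A.1]{FJM02} there is a map $\tilde u$ with $|\nabla\tilde u|\le L$, for a universal $L$, and
\[
\int_{Q_4}|\nabla u-\nabla\tilde u|^2\le C\int_{\{|\nabla u|>4\}}|\nabla u|^2\le C\eps .
\]
We replace $u$ by $\tilde u$. The one-well rigidity estimate \cite[Theorem 3.1]{FJM02} states that $\min_{G\in SO(2)U_k}\int_B|\nabla u-G|^2\le C\int_B\dist^2(\nabla u,SO(2)U_k)$ on every disc $B$. We apply it on a disc $B\subset Q_4$ of radius $2\rho$, with the well that occupies the larger part of $B$. This gives a matrix $G_B$ with
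\begin{multline*}
\int_B|\nabla u-G_B|^2\le C\int_B\dist^2(\nabla u,SO(2)U_\chi)\\
+C\fint_{B_{4\rho}}\int_{B\cap(B-z)}|\chi(x+z)-\chi(x)|\,dx\,dz,
\end{multline*}
because the last term bounds the area of the minority phase in $B$. We cover $Q_3$ by discs of radius $\rho$ whose doubles have bounded overlap. Summing, we find for $\sqrt\eps\le\rho\le\frac14$ that
\[
\int_{Q_3}e_\rho\le C\big(\eps+M(\rho+\eps)+\sqrt\eps\big)\le CM\rho .
\]

\emph{Step 2: Conclusion.} Let $v$ be given by Proposition \ref{prop:iter}, applied with $\sqrt\eps$ in place of $\eps$. Let $X(x_1)$ be the mean of $\p_1v$ over $x_2\in(-1,1)$, and let $Y(x_2)$ be the mean of $\p_2v$ over $x_1\in(-1,1)$. The matrix $(X|Y)$ with these columns is bounded, and its $L^1(Q_1)$ distance from $\nabla v$ is at most $C\|\p_{12}v\|_{L^1(Q_1)}$. Thus
\[
\int_{Q_1}|\nabla u-(X|Y)|^2+\dist^2((X|Y),K)\,dx\le\tau:=CM\exp\big(-c\sqrt{|\log\eps|}\big).
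\]
Choose a point of $Q_1$ such that the value of $\dist^2((X|Y),K)$ there, and its integrals over the horizontal and the vertical line through the point, are at most $C\tau$. Let $(X_0|Y_0)\in K$ be nearest to the value of $(X|Y)$ at this point.

There is exactly one $X_1\ne X_0$ with $(X_1|Y_0)\in K$, and exactly one $Y_1\neq Y_0$ with $(X_0|Y_1)\in K$. By rotation invariance, $\dist(X,\{X_0,X_1\})\le C\dist((X|Y_0),K)$, and similarly for $Y$. So there are $\tilde X(x_1)\in\{X_0,X_1\}$ and $\tilde Y(x_2)\in\{Y_0,Y_1\}$ with $\|(X|Y)-(\tilde X|\tilde Y)\|_{L^2}^2\le C\tau$.

If $d=\cos\kappa$ with $\kappa\in(0,\pi/2)$, then $\det(X_1|Y_1)=\cos3\kappa<d$. Hence $(X_1|Y_1)\notin K$, and
\[
|\{\tilde X=X_1\}|\,|\{\tilde Y=Y_1\}|\le C\tau .
\]
One of the two factors, say the first, is at most $C\sqrt\tau$. Then $(X_0|\tilde Y)$ is the gradient of a simple laminate, and its squared distance from $\nabla u$ in $L^2(Q_1)$ is at most $C(\tau+\sqrt\tau)$. Since $M\ge1$, this proves the theorem. \qed

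\section{Flexibility}\label{sec:flex}

\subsection{Setting}

We continue to use \eqref{eq:normal}. The \emph{slacks} of a matrix are $\delta_j(F):=1-|Fe_j|^2$, and we put $\delta:=\delta_1+\delta_2$. On $\{\det F=d\}$ the set $K$ is given by $\delta_1=\delta_2=0$, and $\cU$ is given by $\delta_1,\delta_2>0$. For $R\ge1$ let
\[
\cU_R:=\{F\in\cU:\ R^{-1}\le\delta_1(F)/\delta_2(F)\le R\}.
\]

\begin{defi}
A \emph{block} for $F$ consists of a parallelogram $\Pi$ of diameter one and a homeomorphism $v$ of $\R^2$ with the following properties. We have $v=Fx$ outside $\Pi$. Up to a null set, $\Pi$ is the disjoint union of finitely many open convex polygons, the \emph{cells}, on which $v$ is affine with gradient in $K^{qc}$. A cell is \emph{pure} if this gradient lies in $K$.
\end{defi}

In each of the three constructions below, the area of $\Pi$ is bounded below by a constant with the same dependence as the other constants. Composing a block with a rotation gives a block for the rotated matrix.

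We satisfy the determinant constraint by means of a generating function. For $H=\left(\begin{smallmatrix}p&q\\q&r\end{smallmatrix}\right)$ with $q>0$ let $\Phi(H)$ be the matrix with the columns
\begin{equation}\label{eq:Phi}
\Phi(H)e_2=\frac1q\begin{pmatrix}d\,r\\1\end{pmatrix},\qquad\Phi(H)e_1=d\,q\,e_1-p\,\Phi(H)e_2 .
\end{equation}
Then $\Phi$ is a diffeomorphism onto $\{\det F=d,\ F_{22}>0\}$. We write $\delta_j(H)$ for $\delta_j(\Phi(H))$. In particular, $\delta_2(H)=1-(1+d^2r^2)/q^2$ does not depend on $p$.

Let $z=(t,y)$, and let $\psi(z)$ be a $C^1$ function which is supported in a parallelogram and is quadratic on each of finitely many convex polygons filling it. Put $S(z):=\frac12z\cdot Hz+\psi(z)$, and suppose that $\nabla^2S$ stays in a compact subset of $\{q>0\}$. Since $S_{ty}>0$, the maps $z\mapsto(t,S_t)$ and $z\mapsto(d\,S_y,y)$ are piecewise affine bi-Lipschitz homeomorphisms. Hence
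\[
v(t,S_t):=(d\,S_y,y)
\]
defines a homeomorphism $v$. Differentiation gives $\nabla v=\Phi(\nabla^2S)$, and $v=\Phi(H)x$ outside a parallelogram. If $\delta_1(\nabla^2S),\delta_2(\nabla^2S)\ge0$, then after a dilation we have a block for $\Phi(H)$. Diameters and widths of the cells change only by bounded factors. It therefore suffices to construct $\psi$.

\subsection{Three building blocks}

The first block prescribes one slack exactly on all of its cells.

\begin{lem}[Removing one slack]\label{lem:taut}
Let $\cD\subset\cU$ be compact, $0\le\delta_*<\min_\cD\delta_2$ and $0<\gamma<\min_\cD\delta_1$. Every $F\in\cD$ has a block with eleven cells, on which $\delta_2=\delta_*$ and $|\delta_1-\delta_1(F)|\le\gamma$. The same holds with the indices $1,2$ exchanged.
\end{lem}

\begin{proof}
The last claim follows by exchanging the coordinates in both the domain and the target. After a rotation, $Fe_1$ is a positive multiple of $e_1$. Then $F=\Phi(H)$, where $H$ has the entries $(p,q,r)=(0,q_0,r_0)$.

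\emph{Step 1: A pyramid.} The condition $\delta_2(H+\nabla^2\psi)=\delta_*$ holds if $\nabla\psi_y=(\alpha,\beta_\pm(\alpha))$, where
\[
\beta_\pm(\alpha):=-r_0\pm d^{-1}\sqrt{(1-\delta_*)(q_0+\alpha)^2-1}.
\]
These functions are smooth near $0$. Their values $\beta_\pm:=\beta_\pm(0)$ satisfy $\beta_-<0<\beta_+$, and $\beta_+'(0)>0$. For small $\eta>0$ and $\theta\in\R$ define $g_i=(\alpha_i,\beta_i)$ by
\[
g_1:=(\eta,\beta_+(\eta)),\qquad g_2:=(\theta\eta,\beta_-(\theta\eta)),\qquad g_3:=(-\eta,\beta_+(-\eta)).
\]
The origin lies in the interior of their convex hull. So $\varphi(z):=(1+\min_ig_i\cdot z)_+$ is a pyramid over a triangle $\Delta$, with its apex over the origin. The vertex $V_{ij}$ of $\Delta$ at which $g_i\cdot z=g_j\cdot z=-1$ has the first coordinate
\[
t_{ij}=\frac{\beta_i-\beta_j}{\alpha_i\beta_j-\alpha_j\beta_i}.
\]
As $\eta\to0$,
\[
\eta t_{12}\to\frac{\beta_+-\beta_-}{\beta_--\theta\beta_+},\qquad\eta t_{32}\to\frac{\beta_+-\beta_-}{-\beta_--\theta\beta_+},\qquad t_{13}\to\frac{\beta_+'(0)}{\beta_+}>0 .
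\]
The function $\eta(t_{12}+t_{32}-t_{13})$ extends smoothly to $\eta=0$. At $\eta=\theta=0$ it vanishes, and its $\theta$-derivative is $2\beta_+(\beta_+-\beta_-)/\beta_-^2\ne0$. By the implicit function theorem, for small $\eta$ we can choose $\theta=O(\eta)$, continuously in $F\in\cD$, such that
\begin{equation}\label{eq:knots}
t_{12}<0<t_{13}<t_{32},\qquad t_{12}+t_{32}=t_{13}.
\end{equation}

\emph{Step 2: Cancelling the volume.} Let $A(t):=\int\varphi(t,y)\,dy$. The $\beta_i$ are distinct and nonzero, so no edge of the pyramid is vertical, and $A\in C^1(\R)$. Moreover, $A$ is quadratic between consecutive points of \eqref{eq:knots} and vanishes outside $[t_{12},t_{32}]$. Such functions form a one-dimensional space, and by \eqref{eq:knots} this space is invariant under $t\mapsto t_{13}-t$. The reflection preserves the integral, so $A(t)=A(t_{13}-t)$.

Put $z_*:=V_{12}+V_{32}$ and
\[
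\psi(t,y):=\int_{-\infty}^y\varphi(t,y')-\varphi\big(z_*-(t,y')\big)\,dy' .
\]
Then $\psi$ is $C^1$ and piecewise quadratic. By the symmetry of $A$ it is supported in the parallelogram $\Pi_0:=\Delta\cup(z_*-\Delta)$. There $\nabla\psi_y$ takes the values $g_1,g_2,g_3$, and we speak of points of \emph{type} $1,2,3$.

The vertical lines through the points \eqref{eq:knots} bound three strips. In these strips the edges cut $\Pi_0$ into trapezoids, some of which are triangles, and $\psi$ is quadratic on each of them. From bottom to top their types are
\begin{equation}\label{eq:types}
(1,2,3),\qquad(1,3,2,3,1),\qquad(3,2,1).
\end{equation}

\emph{Step 3: The other slack.} Across an edge the Hessian jumps by a rank-one matrix, so that $[\psi_{tt}]=[\psi_{ty}]^2/[\psi_{yy}]$. Here $|[\psi_{ty}]|\le2\eta$ and $|[\psi_{yy}]|\ge c\eta$. Hence $\psi_{tt}=O(\eta)$ and $\psi_{ty}=O(\eta)$ everywhere, while $\psi_{yy}$ is bounded. By \eqref{eq:Phi} we have $\delta_1=\delta_1(F)$ on the line $\{p=0,\ q=q_0\}$. Fixing $\eta$ small, we get $|\delta_1-\delta_1(F)|\le\gamma$ on the convex hull of all values of $H+\nabla^2\psi$, including the value $H$ taken outside $\Pi_0$.
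\end{proof}

The second block fills a parallelogram with fine twins. Their distance from the wells decays exponentially away from a fixed set of lines.

\begin{lem}[Twinning]\label{lem:twin}
Let $\cD\subset\cU$ be compact. There are $R,C$ such that for every $F\in\cD$ and $\rho\in(0,1]$ there is a block with at most $C\rho^{-2}$ cells $P$, of diameter at most $\rho$, whose gradients $F_P$ lie in $\cU_R$ and satisfy
\[
\sum_P\delta(F_P)^\sigma\le\frac C{\sigma\rho}\qquad\text{for all }\sigma\in(0,1].
\]
\end{lem}

\begin{proof}
Let $H$, $\psi$ and $\Pi_0$ be as in the previous proof, with $\delta_*=0$ and $\gamma=\frac12\min_\cD\delta_1$. They depend continuously on $F$, so all constants below depend only on $\cD$. We use a small length $w$ and the mesh size $s=\tau w$, where the constant $\tau$ is fixed in Step 3.

On a trapezoid $T=\{t\in I,\ y_-(t)<y<y_+(t)\}$ let $H_T$ be the value of $H+\nabla^2\psi$, and put
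\[
\vartheta:=e^{-(y-y_-(t))/w}+e^{-(y_+(t)-y)/w}.
\]
Outside $\Pi_0$ put $\vartheta:=1$. Within each of the three strips, $\vartheta$ changes by at most a bounded factor over distances of order $w$.

\emph{Step 1: Creating slack.} Let $\psi^w$ be the convolution of $\psi$, in the variable $y$ only, with $\frac1{2w}e^{-|y|/w}$. Then $H^w:=H+\nabla^2\psi^w$ is a convex combination of the values of $H+\nabla^2\psi$ on a vertical line. Hence $\delta_1(H^w)\ge c$. In each trapezoid $T$,
\begin{equation}\label{eq:Hw}
|H^w-H_T|+w|\nabla H^w|\le C\vartheta .
\end{equation}

We claim that $\delta_2(H^w)\ge c\vartheta$. The slack $\delta_2$ is comparable to the concave function $\Gamma:=q-\sqrt{1+d^2r^2}$. This function is positive at $H$ and vanishes for the three types, which have distinct values of $r$. Let $\omega_i$ be the total weight of type $i$ in the convex combination. Strict convexity of $\sqrt{1+d^2r^2}$ gives
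\[
\Gamma(H^w)\ge c\Big(1-\omega_1-\omega_2-\omega_3+\sum_{i<j}\omega_i\omega_j\Big)\ge c\big(1-\max_i\omega_i\big).
\]
By \eqref{eq:types}, two trapezoids of the same type meet a common vertical line only in the middle strip. There they are separated by the trapezoid of type $2$, whose height is bounded below, and so it exceeds $2w$. At a point of type $i$, the vertical interval of length $w$ beyond the nearer end of the trapezoid is therefore free of type $i$. At any other point, one of the two adjacent vertical intervals of length $w$ is free of type $i$. In both cases $1-\omega_i\ge c\vartheta$, which proves the claim.

At vertical distance $D>0$ from $\Pi_0$ we have $|\nabla^k\psi^w|\le Cw^{2-k}e^{-D/w}$ for $k\le3$. Outside the three strips $\psi^w=0$. Write $\Pi_0=\{l_1,\dots,l_4\le0\}$ with affine functions $l_i$ and $|\nabla l_i|=1$. Let $\chi_0$ be a smooth cut-off which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$, and put
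\[
\psi_0:=\psi^w\prod_{i=1}^4\chi_0(l_i/w-L).
\]
Where the product differs from $1$ we have $|\nabla^2\psi_0|\le Ce^{-cL}$. We fix $L$ large. Then everywhere
\begin{equation}\label{eq:psi0}
\delta_1(H+\nabla^2\psi_0)\ge c,\qquad c\vartheta\le\delta_2(H+\nabla^2\psi_0)\le C\vartheta,
\end{equation}
and $|\nabla^3\psi_0|\le C\vartheta/w$ inside the strips.

\emph{Step 2: Inserting the twins.} Fix a trapezoid $T$. By \eqref{eq:Phi}, the function $\lambda\mapsto\delta_1(H_T+\lambda e_1\otimes e_1)$ is a concave quadratic polynomial. Its roots $\lambda_-<0<\lambda_+$ are bounded and bounded away from zero.

Divide $I$ into equal intervals with length in $[s,2s]$. On each of them let $\pi_T''$ take the values $\lambda_+,\lambda_-,\lambda_+$ on three consecutive subintervals, symmetrically about the midpoint and with mean zero. Then $\pi_T\in C^1$ can be chosen such that $\pi_T$ and $\pi_T'$ vanish at all division points. We have $|\pi_T|\le Cs^2$ and $|\pi_T'|\le Cs$.

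Let $\chi_1$ be smooth and nonincreasing, with $\chi_1(\xi)=1-\xi$ for $\xi\le\frac12$ and $\chi_1(\xi)=0$ for $\xi\ge1$. For a constant $N\ge2$ put $\gamma_T:=\chi_1(N\vartheta)$ in $T$ and $\gamma_T:=0$ elsewhere. Then $\psi_T:=\gamma_T\,\pi_T(t)$ is $C^1$ on $\R^2$. Consider
\[
\tilde H:=H+\nabla^2\psi_0+\sum_T\gamma_T\,\pi_T''\,e_1\otimes e_1 .
\]
The sum does not affect $\delta_2$. Where $\gamma_T>0$, concavity and \eqref{eq:Hw} give
\[
\delta_1(\tilde H)\ge(1-\gamma_T)\delta_1(H_T)-C\vartheta\ge(cN-C)\vartheta .
\]
We fix $N$ so large that the right side is at least $\vartheta$. In the same region $\delta_1(\tilde H)\le C(1-\gamma_T)+C\vartheta\le C\vartheta$. Where all $\gamma_T$ vanish, $\vartheta$ is bounded below and \eqref{eq:psi0} applies. Altogether,
\begin{equation}\label{eq:both}
c\vartheta\le\delta_j(\tilde H)\le C\vartheta\qquad\text{for }j=1,2.
\end{equation}
Since $|\nabla^k\gamma_T|\le Cw^{-k}\vartheta$ in $T$ for $k=1,2,3$, we also have, away from the jumps of $\pi_T''$,
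\[
|\nabla^2\psi_T-\gamma_T\pi_T''e_1\otimes e_1|\le C\tau\vartheta,\qquad|\nabla^3\psi_T|\le C\vartheta/w .
\]

\emph{Step 3: Interpolation and counting.} We use the Powell--Sabin interpolant \cite{PS77}, \cite[Section 6.3]{LS07} in the following form. Take a rectangular grid whose side lengths are comparable to $s$, and cut each rectangle along a diagonal. Let $f\in C^1(\R^2)$ be of class $W^{3,\infty}$ on each rectangle. Then there is a $C^1$ function $f^s$ which is quadratic on each of six subtriangles of every triangle. It vanishes on the rectangles on which $f$ vanishes, and on every rectangle
\[
\|\nabla^2(f^s-f)\|_\infty\le Cs\|\nabla^3f\|_\infty .
\]
(On each triangle $f^s$ depends only on $f$ and $\nabla f$ at the vertices, and quadratics are reproduced.)

We apply this to $\psi_0$, with a grid that contains the boundaries of the strips. We apply it to each $\psi_T$, with a grid that also contains the lines on which $\pi_T''$ jumps. The sum $\Psi$ of these twelve interpolants satisfies
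\[
|H+\nabla^2\Psi-\tilde H|\le C\tau\vartheta .
\]
We fix $\tau$ so small that \eqref{eq:both} holds for $H+\nabla^2\Psi$, with other constants, and that $\Psi$ is supported in the parallelogram $\{l_i\le(L+2)w\}$. Then all gradients lie in $\cU_R$ for a fixed $R$.

As cells we take the intersections of this parallelogram with the common refinement of the twelve triangulations. They are convex polygons of diameter at most $Cs$, and each square of side $s$ meets at most $C$ of them. So there are at most $Cs^{-2}$ cells. Inside the parallelogram, each of the sets $\{\vartheta>e^{-1}\}$ and $\{e^{-j-1}<\vartheta\le e^{-j}\}$, $j\ge1$, lies in boundedly many bands of width $Cw$. It therefore meets at most $Cw/s^2$ cells. By \eqref{eq:both},
\[
\sum_P\delta(F_P)^\sigma\le\frac{Cw}{s^2}\sum_{j\ge0}e^{-j\sigma}\le\frac C{\sigma w}.
\]
It remains to take $w=c\rho$.
\end{proof}

The third block concentrates a small slack in thin cells.

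\begin{lem}[Concentration]\label{lem:dilute}
For every $R\ge1$ there are $\bar\delta_R>0$, a compact set $\cD_R\subset\cU$ and a constant $C$ with the following property. Every $F\in\cU_R$ with $\delta(F)\le\bar\delta_R$ has a block with nine cells. Two of them are pure. The other seven have gradients in $\cD_R$ and width at most $C\delta(F)$.
\end{lem}

\begin{proof}
\emph{Step 1: A pure state near $F$.} Write $\delta=\delta(F)$. We have $\dist(F,K)\le C\delta$. After a rotation, $F=\Phi(H)$ with $|H-H_0|\le C\delta$, where $H_0$ has the entries $(p_0,1,0)$ and $p_0=\pm\sqrt{1-d^2}$. By \eqref{eq:Phi}, the differential of $(\delta_1,\delta_2)$ at $H_0$ is
\[
\ell(\dot p,\dot q,\dot r)=\big(-2(d^2-p_0^2)\dot q-2p_0(\dot p-d^2\dot r),\ 2\dot q\big).
\]
It is onto, and its kernel is spanned by $\mathrm{diag}(d^2,1)$. We replace the variable $t$ by $d\cdot t$. Then the kernel is spanned by the identity, and the pure states near $H_0$ form a curve $H_0+\omega\,\mathrm{Id}+O(\omega^2)$.

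Since $\ell(H-H_0)=(\delta_1,\delta_2)+O(\delta^2)$, the traceless part of $H-H_0$ has size comparable to $\delta$. As $\omega$ runs through $[-C\delta,C\delta]$, the difference between $H$ and the pure state passes from positive to negative definite. Given $\tau\in(0,1)$, we thus find a pure state $H_*$ and orthonormal vectors $\nu,\nu'$ with
\[
H-H_*=\lambda(\nu\otimes\nu-\tau^2\nu'\otimes\nu'),\qquad c\delta\le\lambda\le C\delta .
\]
Now $\ell(\nu'\otimes\nu')=-\ell(\nu\otimes\nu)$, and so $(\delta_1,\delta_2)=\lambda(1+\tau^2)\ell(\nu\otimes\nu)+O(\delta^2)$. As $F\in\cU_R$, both components of $\ell(\nu\otimes\nu)$ are at least some $c_R>0$ if $\delta$ is small. The constant $c_R$ does not depend on $\tau$.

\emph{Step 2: The rhombus.} Let $m>0$, $\xi_0:=m/(1+2m)$ and $\eta_0:=1-2\xi_0$. We divide $\{|\xi|+|\eta|\le1\}$ into nine polygons by joining each corner of the rectangle $[-\xi_0,\xi_0]\times[-\eta_0,\eta_0]$ to the two neighboring points among $(\pm1,0)$, $(0,\pm1)$. Let $\Psi$ be even in $\xi$ and in $\eta$, let it vanish for $|\xi|+|\eta|\ge1$, and in the first quadrant let
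\[
\Psi:=\begin{cases}
\frac m2\big(\frac{(1-\xi)^2}{1+m}-\eta^2\big)&\text{in the triangle to the right of the rectangle},\\
\frac12(1-\xi-\eta)^2&\text{in the triangle with vertices }(1,0),(0,1),(\xi_0,\eta_0),\\
\frac14(1-\eta)^2-\frac12\xi^2&\text{in the triangle above the rectangle},\\
\frac12(\xi_0-\xi^2-m\eta^2)&\text{in the rectangle}.
\end{cases}
\]
The differences of neighboring polynomials are multiples of $(1-\xi-(1+m)\eta)^2$, $(1-\eta-2\xi)^2$, $(\eta-\eta_0)^2$ and $(\xi-\xi_0)^2$. Each vanishes to second order on the common edge, so $\Psi\in C^1$. Apart from the triangles to the left and right of the rectangle, all cells have width at most $Cm$.

For a small $\beta>0$ we take $m:=\lambda/\beta$ and $k:=\tau\sqrt{1+m}$, and put
\[
\psi(z):=\beta k^2\,\Psi(z\cdot\nu',\,z\cdot\nu/k).
\]
In the left and right triangles $\nabla^2\psi=H_*-H$, so these cells are pure. In the other cells $\nabla^2\psi$ equals
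\[
\beta(\nu\pm k\nu')\otimes(\nu\pm k\nu'),\quad\beta\big(\tfrac12\nu\otimes\nu-k^2\nu'\otimes\nu'\big)\quad\text{or}\quad-\beta k^2\nu'\otimes\nu'-\lambda\nu\otimes\nu .
\]
We first fix $\tau$ small in terms of $c_R$. If $m\le1$, then in these seven cells both slacks are at least $c_R\beta\tau^2-C(\beta^2+\delta)$. We then choose $\beta$ and finally $\bar\delta_R$ so small that $m\le1$ and that this number is at least $c_R\beta\tau^2/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flex}}

For a convex polygon $P$ and $\sigma\in(0,1]$ put
\[
\cL(P):=(\diam P)^{1+\sigma},\qquad\cN(P):=\diam P\,(\wid P)^\sigma\le\cL(P).
\]
The construction does not depend on $\sigma$. All estimates hold for all $\sigma\in(0,1]$ at once.

\emph{Step 1: Inserting a block.} Suppose that a map is affine on a cell $P$, and let $(\Pi,v)$ be a block for its gradient. Consider the dyadic grids generated by $\Pi$. Up to a null set, $P$ is the union of the maximal tiles $\Pi_i$ contained in it. A maximal tile of diameter $r$ satisfies $r\le C\wid P$ and lies within $2r$ of $\p P$. There are thus at most $C\diam P/r$ such tiles, and
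\begin{equation}\label{eq:tile}
\sum_i\cL(\Pi_i)\le\frac C\sigma\,\cN(P).
\end{equation}
We \emph{insert} the block by placing a translated and dilated copy of $v$ in each tile. This does not change the map outside $P$.

In the original coordinates, the matrices in $K^{qc}$ have singular values in $[b,a]$. A replacement in one tile therefore preserves the property of being a homeomorphism with the bounds in (a). These bounds pass to uniform limits, so they hold throughout the construction.

\emph{Step 2: Returning to a fixed compact set.} Let $\cD_0$ be the compact set of Lemma \ref{lem:dilute} for $R=2$. Let $\cD\subset\cU$ be any compact set. We claim that a cell $P$ with gradient in $\cD$ can be replaced by cells $P'$ with gradients in $K\cup\cD_0$ such that
\begin{equation}\label{eq:return}
\sum_{P'}\cL(P')\le C(\cD)\,\sigma^{-3}\cN(P).
\end{equation}
Choose $\delta_*>0$ with $3\delta_*\le\bar\delta_2$ and $4\delta_*\le\min_\cD\min\{\delta_1,\delta_2\}$. Inserting the block of Lemma \ref{lem:taut} gives cells with $\delta_2=\delta_*$ and $\delta_1\ge2\delta_*$. Inserting it again, with the indices exchanged and $\gamma=\delta_*/2$, gives cells with $\delta_1=\delta_*$ and $|\delta_2-\delta_*|\le\delta_*/2$. In these we insert the block of Lemma \ref{lem:dilute} with $R=2$. Each of the three blocks has at most eleven cells, so \eqref{eq:return} follows from \eqref{eq:tile}.

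\emph{Step 3: One generation.} Let $P$ have its gradient in $\cD_0$, and let $\rho\in(0,1]$. We claim that $P$ can be replaced by cells $P'$ of diameter at most $\rho\diam P$, with gradients in $K\cup\cD_0$, such that
\begin{equation}\label{eq:gen}
\sum_{P'\text{ pure}}\cL(P')\le\frac C{\rho\sigma^6}\,\cN(P),\qquad\sum_{P'\text{ not pure}}\cN(P')\le\frac C{\sigma^6}\,\cN(P),
\end{equation}
where $C$ depends only on $d$. The important point is that $\rho$ does not appear in the second estimate.

First insert the block of Lemma \ref{lem:twin} for $\cD=\cD_0$, and let $R$ be the constant of that lemma. By \eqref{eq:tile}, the new cells $\tilde P$ satisfy
\[
\sum\cL(\tilde P)\le\frac C{\rho\sigma}\cN(P),\qquad\sum\delta(F_{\tilde P})^\sigma\cL(\tilde P)\le\frac C{\sigma^2}\cN(P).
\]
If $\delta(F_{\tilde P})\le\bar\delta_R$, insert the block of Lemma \ref{lem:dilute} in $\tilde P$. The resulting pure cells have total $\cL$ at most $C\sigma^{-1}\cL(\tilde P)$. The others have total $\cN$ at most $C\sigma^{-1}\delta(F_{\tilde P})^\sigma\cL(\tilde P)$, because they are thin. If $\delta(F_{\tilde P})>\bar\delta_R$, keep $\tilde P$. The latter bound then holds trivially.

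The cells that are not pure now have total $\cN$ at most $C\sigma^{-3}\cN(P)$. Their gradients lie in the fixed compact set $\cD_R\cup\{F\in\cU_R:\delta(F)\ge\bar\delta_R\}$. We apply Step 2 to them and obtain \eqref{eq:gen}.

\emph{Step 4: Iteration.} Start from $u=Fx$ and the maximal dyadic squares in $\Omega$. Since $\Omega$ is Lipschitz, their total $\cL$ is at most $C(\Omega)/\sigma$. Apply Step 2 with $\cD=\{F\}$, and call the result generation $0$. For $k\ge1$, obtain generation $k$ by applying Step 3, with
\[
\rho_k:=(k+1)^{-k},
\]
to all cells of generation $k-1$ that are not pure. Pure cells are never changed again. The cells of generation $k$ have diameter at most
\[
D_k:=\rho_1\cdots\rho_k\diam\Omega\le C\exp(-ck^2\log k).
\]
Hence the maps converge uniformly to a map $u$ which satisfies (a). Let $\Sigma$ be the complement in $\overline\Omega$ of the union of all pure cells. Then (b) holds.

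For (c), let $\Lambda:=|\log\eps|$ be large and take $\sigma:=1/\Lambda$, so that $\eps^{-\sigma}=e$. Let $k$ be the first index with $D_k\le\eps$. Then $k\le C\sqrt{\Lambda/\log\Lambda}$. Up to a null set, the $\eps$-neighborhood of $\Sigma$ is covered by three kinds of sets:
\begin{itemize}
\item the $\eps$-neighborhood of $\p\Omega$, which has area $O(\eps)$;
\item the cells $P$ of generation $k$ that are not pure, each of area at most $\diam P\wid P\le\eps^{1-\sigma}\cN(P)$;
\item the points within $\eps$ of the boundary in a pure cell $P$ of generation at most $k$, which have area at most $C\min\{\eps\diam P,(\diam P)^2\}\le C\eps^{1-\sigma}\cL(P)$.
\end{itemize}
By \eqref{eq:return} and \eqref{eq:gen}, the total area is at most
\[
C(F,\Omega)\,\eps\,\rho_k^{-1}(C\Lambda)^{6k+4}\le\eps\exp(Ck\log\Lambda)\le\eps\exp\big(C\sqrt{\Lambda\log\Lambda}\big)
\]
for small $\eps$, with $C$ depending only on $d$. \qed

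\section{The Scaling Law}\label{sec:scaling}

We first show that laminates cannot attain boundary data in $\cU$, even in the limit of infinitely fine twins. Call $x$ a point of \emph{type $j$} for $u$ if $\p_ju$ is a constant unit vector in a neighborhood of $x$.

\begin{lem}\label{lem:chord}
Let $F\in\cU$, and let $u$ be a Lipschitz map with $u=Fx$ on $\p\Omega$. Then some point of $\Omega$ is neither of type $1$ nor of type $2$.
\end{lem}

\begin{proof}
Suppose not. Then $\p_{12}u=0$ in $\Omega$. If all points are of type $1$, then a horizontal chord of $\Omega$ is mapped isometrically onto a segment. The boundary condition gives $|Fe_1|=1$, which is false.

Otherwise let $x$ be a point that is not of type $1$. Since $\p_2\p_1u=0$, no point of the vertical chord through $x$ is of type $1$. This chord therefore consists of points of type $2$. Hence $|Fe_2|=1$, which is again false.
\end{proof}

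\begin{proof}[Proof of the lower bound in Theorem \ref{thm:scaling}]
Let $\Lambda:=|\log\eps|$. Suppose that, along a sequence $\eps\to0$, there are deformations $u_\eps$ with the given boundary values and with energy at most $\eps\exp(\frac12c_*\sqrt\Lambda)$ in one of the three models. We extend them by $Fx$. They are bounded in $H^1_{loc}$, and a subsequence converges weakly to a map $u$. Its gradient lies in the convex hull of $K$ in $\Omega$, and $u=Fx$ outside $\Omega$. In particular, $u$ is Lipschitz.

Let $Q$ be a square as in Theorem \ref{thm:rigid} with $Q^*\Subset\Omega$. By Lemma \ref{lem:spin} there are $\chi_\eps$ such that, for small $\eps$,
\[
\int_{Q^*}\dist^2(\nabla u_\eps,SO(2)U_{\chi_\eps})\le\sqrt\eps,\qquad|D\chi_\eps|(Q^*)\le C\exp\big(\tfrac12c_*\sqrt\Lambda\big).
\]
We apply Theorem \ref{thm:rigid} with $\sqrt\eps$ in place of $\eps$. It gives simple laminates $v_\eps$ with
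\[
\int_Q|\nabla u_\eps-\nabla v_\eps|^2\le C\exp\Big(\big(\tfrac12-\tfrac1{\sqrt2}\big)c_*\sqrt\Lambda\Big)\to0 .
\]
Thus $\p_1u$ or $\p_2u$ is a constant unit vector in $Q$. Since $Q$ was arbitrary, this contradicts Lemma \ref{lem:chord}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:scaling}]
We use the original coordinates. Let $u$ and $\Sigma$ be as in Theorem \ref{thm:flex}, and restrict $u$ to the lattice. By (H2), only atoms within $1/n$ of $\Sigma$ contribute to $H_n$, and each contributes at most $Cn^{-2}$. Hence
\[
H_n(u)\le C|\{\dist(\cdot,\Sigma)\le2/n\}|,
\]
and the bound follows from (c).

If $a/b<\sqrt2$, this deformation also satisfies the non-interpenetration condition. Indeed, for any $r\ne0$ consider the triangle with vertices $u(x)$, $u(x+re_1)$ and $u(x+re_2)$. By (a), two of its side lengths lie in $|r|\,[b,a]$ and the third lies in $\sqrt2|r|\,[b,a]$. Since $\sqrt2a<2b$ and $a<(1+\sqrt2)b$, the triangle is never degenerate. Its orientation is continuous in $r\neq0$, and it is positive for large $|r|$ because $u=Fx$ outside $\Omega$. So it is positive for $r=\pm1/n$.

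For $E_\eps$, let $\zeta_\eps$ be a cut-off with $|\nabla\zeta_\eps|\le C/\eps$ which vanishes within $2\eps$ of $\R^2\setminus\Omega$ and equals $1$ at distances greater than $3\eps$. Put $u_\eps:=Fx+(\zeta_\eps(u-Fx))*\phi_\eps$. Then $|\nabla u_\eps|+\eps|\nabla^2u_\eps|\le C$. At points of $\Omega$ with $\dist(\cdot,\Sigma)>4\eps$, the gradient of $u_\eps$ is locally constant and lies in $K$. Thus (c) gives the bound for $E_\eps$. The bound for $E^{sh}_\eps$ follows from Lemma \ref{lem:spin}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Under the first assumption, $P_\eps(\chi,Q^*)\le C\exp(c\sqrt{|\log\eps|})$ for every square with $Q^*\subset\Omega$. We let $\eps\to0$ in Theorem \ref{thm:rigid}. It follows that $\nabla u$ is a limit in $L^2(Q)$ of gradients of simple laminates, and so $u$ is a simple laminate in $Q$.

For the map of Theorem \ref{thm:flex} we have $\omega(r)\le|\{\dist(\cdot,\Sigma)\le r\}|$. By Lemma \ref{lem:chord}, there is a point of $\Omega$ near which this map is not a simple laminate.
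\end{proof}

\appendix

\section{Comparison with the Sharp Interface Energy}\label{app:spin}

Part (a) of the next lemma is the spin argument of \cite[Appendix A]{KLR}. Part (b) is the usual Modica--Mortola estimate.

\begin{lem}\label{lem:spin}
\begin{itemize}
\item[(a)] Let $V\Subset\Omega$ be open and let $n$ be large. For every lattice deformation $u$ there is $\chi:V\to\{0,1\}$ with
\[
\int_V\dist^2(\nabla u,SO(2)U_\chi)+\frac1n|D\chi|(V)\le CH_n(u).
\]
\item[(b)] For every $u\in H^2(\Omega,\R^2)$ there is $\chi$ with $E^{sh}_\eps(u,\chi)\le CE_\eps(u)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $h_x$ be the value of $h$ at the atom $x$, and let $k(x)$ attain the minimum in (H1). Put $\chi:=k(x)$ on $\Delta_x^+\cup\Delta_x^-$. The bulk term is bounded by (H1).

Suppose that $k(x)\ne k(x')$ for neighbors $x'=x+e_j/n$. The rescaled length of the bond between them is within $C\sqrt{h_x}$ of one of the numbers $a,b$, and within $C\sqrt{h_{x'}}$ of the other. Hence $h_x+h_{x'}\ge c$. There are thus at most $Cn^2H_n(u)$ such bonds near $V$. Every edge across which $\chi$ jumps has length at most $2/n$ and lies within $2/n$ of such a bond. This bounds $|D\chi|(V)$ by $CnH_n(u)$.

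(b) Let $\bar c$ be the distance between the wells, and let $g:=\dist(\nabla u,SO(2)U_0)$. Where $\bar c/3<g<2\bar c/3$ we have $\dist(\nabla u,K)\ge\bar c/3$. By the coarea formula there is $t\in(\bar c/3,2\bar c/3)$ such that the characteristic function $\chi$ of $\{g>t\}$ satisfies
\[
|D\chi|(\Omega)\le C\int_\Omega\dist(\nabla u,K)|\nabla^2u|\le\frac C\eps E_\eps(u).
\]
By the choice of $t$ we also have $\dist(\nabla u,SO(2)U_\chi)\le C\dist(\nabla u,K)$.
\end{proof}

\end{document}
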